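\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\free}{\mathsf f}
\newcommand{\Red}{\mathsf{red}}
\DeclareMathOperator{\Cov}{Cov}

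\title[Surface-induced disorder in the Potts model]{Surface-induced disorder in the Potts model\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $q$-state Potts model on a half-space of $\Z^d$ bounded by a free wall. In 1982, Lipowsky predicted from Landau theory that at a first-order transition the magnetization on such a wall does not jump. Instead it vanishes as a power of $\beta-\beta_c$, screened from the ordered bulk by a disordered layer of logarithmically diverging thickness. We prove, for every $d\geq3$ and $q\geq3$, that the surface magnetization is zero at $\beta_c$, that it is at most $C(\beta-\beta_c)^{(d-2)/(6d-8)}$ above $\beta_c$, and that the layer has at least logarithmic thickness. When the disordered phase has exponential decay of correlations at $\beta_c$, as it does for large $q$, we improve the exponent to $\kappa/\lambda-o(1)$, where $\kappa$ and $\lambda$ are the decay rates of its spin and energy correlations. We show that this ratio is at least the Landau value $1/2$. The proof uses the invariance of the half-space under a shift of its wall to show that the ordered and disordered systems have nearly the same energy there.
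\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Given a finite graph $(V,E)$ and couplings $J_e\geq0$, the $q$-state Potts model assigns to a coloring $\sigma\in\{1,\ldots,q\}^V$ the probability
\begin{equation}\label{eq:potts}
\mu_J(\sigma)=\frac1{Z_J}\exp\Big(\sum_{e=\{u,v\}\in E}J_e\one_{\{\sigma_u=\sigma_v\}}\Big)\,.
\end{equation}
On $\Z^d$, $d\geq2$, with all nearest-neighbor couplings equal to $\beta$, the model is spontaneously magnetized above a critical value $\beta_c=\beta_c(d,q)$ and has a unique Gibbs measure below it. Our subject is the model on the half-space $\bH=\Z^{d-1}\times\{1,2,\ldots\}$. Write $\fe_1,\ldots,\fe_d$ for the unit vectors, and
\[
\Lambda_{n,H}=\{-n,\ldots,n\}^{d-1}\times\{1,\ldots,H\}\,.
\]
Let $\mu_{\beta,h,N}$ be the model on $\Lambda_{N,N}$ in which $\bH\setminus\Lambda_{N,N}$ is colored $\Red$ and each $\Red$ site of the box carries an extra weight $e^h$, $h\geq0$. Nothing lies under the bottom face, which is the \emph{free wall}. The magnetization at height $k$ is
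\begin{equation}\label{eq:mk}
m_k(\beta,h,N)=\frac{q\,\mu_{\beta,h,N}(\sigma_{k\fe_d}=\Red)-1}{q-1}\,,\qquad m_k(\beta)=\lim_{N\to\infty}m_k(\beta,0,N)\,,
\end{equation}
and $m_1(\beta)$ is the \emph{surface magnetization}.

For $d\geq3$ and $q\geq3$ the bulk transition is expected to be of first order, so that the bulk magnetization is positive at $\beta_c$. This is a theorem when $q$ is large~\cite{KS,LMMRS} and when $d$ is large~\cite{BC}. Lipowsky~\cite{Lip} (see also~\cite{LS}) found within Landau theory that a free wall should not share this discontinuity. As $\beta\downarrow\beta_c$, a layer of the disordered phase should grow between the wall and the ordered bulk, to a thickness of order $\log\frac1{\beta-\beta_c}$, and $m_1(\beta)$ should vanish like $(\beta-\beta_c)^{1/2}$. The effect is known as \emph{surface-induced disorder}, and it has been studied extensively in the physics of alloys; see~\cite{HSB} and its references. For the planar Potts model, Igl\'oi and Carlon~\cite{IC} exhibited it by an exact solution of the limit $q\to\infty$ and numerically for finite $q$. We know of no earlier proof that $m_1(\beta_c)=0$ for any $d\geq3$ and $q\geq3$.

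The difficulty is that at $\beta_c$ the disordered layer has no bulk free energy advantage. It must be held open by the entropic repulsion between the order--disorder interface and the wall, and one has to exclude that other interactions between the two bind them together.

\subsection{Main results}
We measure the distance to the transition point by
\begin{equation}\label{eq:delta}
\delta=(\beta-\beta_c)_++h+1/N\,.
\end{equation}
Our first result makes no assumption on the order of the bulk transition.

\begin{theorem}\label{thm:main}
Fix integers $d\geq3$ and $q\geq3$, and let $a=\frac{d-2}{6d-8}$. There exists $C>1$ such that, for all $\beta,h\geq0$ and $1\leq k\leq N$,
\[
m_k(\beta,h,N)\leq C^k\delta^{a}\,.
\]
In particular, $m_k(\beta_c)=0$ for every $k$, and $m_1(\beta)\leq C(\beta-\beta_c)^a$ for every $\beta\geq\beta_c$.
\end{theorem}

Thus, for some $c>0$, the magnetization is at most $\delta^{a/2}$ throughout a layer of thickness $c\log(1/\delta)$. By the standard uniqueness criterion of~\cite{ACCN}, the Potts model on $\bH$ has a unique Gibbs measure at $\beta_c$, even when $q+1$ phases coexist on $\Z^d$.

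The second result expresses the exponent and the thickness through bulk quantities. Let $\mu^\free$ be the Potts measure on $\Z^d$ at $\beta_c$ with free boundary conditions. Its spin and energy rates are
\begin{align}
\kappa&=-\lim_{j\to\infty}\tfrac1j\log\big(\mu^\free(\sigma_0=\sigma_{j\fe_d})-\tfrac1q\big)\,,\label{eq:kappa}\\
\lambda&=-\lim_{j\to\infty}\tfrac1j\log\Cov_{\mu^\free}\big(\one_{\{\sigma_0=\sigma_{\fe_1}\}},\one_{\{\sigma_{j\fe_d}=\sigma_{j\fe_d+\fe_1}\}}\big)\,.\label{eq:lambda}
\end{align}
Both limits exist (Proposition~\ref{prop:rates}). The random-cluster representation gives a meaning to $m_k$, $\kappa$ and $\lambda$ for every real $q>1$; see Section~\ref{subsec:fk}.

\begin{theorem}\label{thm:rates}
Fix $d\geq2$ and a real $q>1$ for which $\kappa>0$. Then $\kappa\leq\lambda\leq2\kappa$, and for every $0<\epsilon<1/2$ there exists $C_\epsilon$ such that, for all $\beta,h\geq0$ and $1\leq k\leq N$,
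\[
m_k(\beta,h,N)\leq C_\epsilon\, e^{\kappa k}\,\delta^{\kappa/\lambda-\epsilon}\,.
\]
In particular, $m_1(\beta)\leq(\beta-\beta_c)^{1/2-o(1)}$ as $\beta\downarrow\beta_c$, and $m_k(\beta)\to0$ uniformly over the heights $k\leq(1-\epsilon)\lambda^{-1}\log\frac1{\beta-\beta_c}$.
\end{theorem}

The hypothesis $\kappa>0$ holds in every dimension once $q$ is large (\cite{LMMRS}, \cite[\S7.5]{Gri}), and for $d=2$ whenever $q>4$~\cite{DGHMT}.

\begin{remark}
We expect the exponent $\kappa/\lambda$ to be sharp when the order--disorder interface is rigid. Heuristically, an interface at height $\ell$ is repelled with a force $e^{-\lambda\ell}$, which balances $\beta-\beta_c$, and it induces a magnetization $e^{-\kappa\ell}$ on the wall. Landau theory has $\lambda=2\kappa$. We prove upper bounds on $m_k$ only, and do not address lower bounds on $m_1(\beta)$ for $\beta>\beta_c$.
\end{remark}

\begin{remark}
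By monotonicity, both theorems remain valid if couplings near the wall are weakened. They cannot hold for arbitrary enhancements when $d\geq3$, since a strongly coupled surface layer orders by itself.
\end{remark}

\subsection{Related work and proof ideas}
For Bernoulli percolation ($q=1$), the absence of an infinite cluster in a half-space at criticality is the theorem of Barsky, Grimmett and Newman~\cite{BGN}. For the Ising model, $m_1(\beta_c)=0$ follows from the continuity of the bulk transition~\cite{ADS}, and for $1<q<2$ it follows in the same way from the recent work of Wu and Yang~\cite{WY}. That route is closed at a first-order transition. For large $q$ and $d\geq3$, Dobrovolny, Laanait and Ruiz~\cite{DLR1,DLR2} established first-order transitions in the surface coupling, at bulk temperatures away from the transition point. Gunaratnam, Krachun, Panagiotis, Panis and Severo~\cite{GKPPS} proved uniqueness of half-space random-cluster measures for almost every temperature and boundary field, which carries no information about the single value $\beta_c$.

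We compare two systems in one box: an upper one with parameters $(\beta,h)$ and $\Red$ boundary conditions, and a lower one at $\beta_c$ with free boundary conditions. Adding a layer to the box changes the difference of their free energies by $O(\delta)$ per unit area on average. The layer may equally well be attached under the wall, by turning on its couplings gradually. This writes the same change as an integral of energy differences on the wall. These differences are all nonnegative, so they are $O(\delta)$ on average.

This step is a lattice counterpart of the contact theorem, which equates the density of a fluid at a hard wall with its bulk pressure divided by the temperature~\cite{Leb60}. Integration over the couplings of one layer is the basic tool of Fr\"ohlich and Pfister~\cite{FP} for wetting in the Ising model. Chen, Gheissari and Lubetzky~\cite[\S2.3]{CGL} use its random-cluster form, together with monotonicity, to compare the costs of a vertical shift under two boundary conditions.

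It remains to convert a bound on the energy into a bound on the magnetization. For Theorem~\ref{thm:main}, proved in Section~\ref{sec:power}, we show that the ratio of the two-point functions of the two systems varies slowly along the wall. The inequality behind this is a Cauchy--Schwarz variant of Lebowitz's inequality~\cite{Leb77} (see also~\cite{MMP}), proved with Ginibre's duplicate variables~\cite{Gin}. The lower two-point function decays by the infrared bound~\cite{FSS}, so the upper one must decay as well. For Theorem~\ref{thm:rates}, proved in Section~\ref{sec:refined}, we show that the energy difference grows with the height at rate at most $\lambda$, while a cluster from the wall must pay the rate $\kappa$ to reach a height where the two systems differ. The two rates are compared in Section~\ref{sec:rates}.

\section{A power-law upper bound}\label{sec:power}

After recalling the random-cluster model, we prove the energy estimate on which both theorems rest (Proposition~\ref{prop:wall}), and then deduce Theorem~\ref{thm:main}.

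\subsection{The random-cluster model}\label{subsec:fk}
For real $q>1$, the random-cluster measure with couplings $J$ on a finite graph is
\[
\pi_J(\omega)=\frac1{Z_J}\,q^{\mathsf k(\omega)}\prod_{e:\,\omega_e=1}(e^{J_e}-1)\,,\qquad\omega\in\{0,1\}^E\,,
\]
where $\mathsf k(\omega)$ counts the open clusters. Put $\tau_J(x,y)=\pi_J(x\leftrightarrow y)$ and $p_e=1-e^{-J_e}$. For integer $q$, coloring the clusters independently and uniformly produces $\mu_J$. We use the following standard facts~\cite[Chapters 1--4]{Gri}.

\begin{enumerate}
\item \emph{Monotonicity.} The measure $\pi_J$ satisfies the FKG inequality, and it stochastically dominates $\pi_{J'}$ if $J\geq J'$. The values $J_e=0$ and $J_e=\infty$ correspond to conditioning $e$ to be closed and open, respectively.
\item \emph{Finite energy.} Given all other edges, $e$ is open with probability between $\frac{p_e}{p_e+q(1-p_e)}$ and~$p_e$.
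\item \emph{Derivatives.} For $e=\{u,v\}$ and any event $A$,
\begin{align}
\partial_{J_e}\log Z_J&=\frac{\pi_J(\omega_e=1)}{p_e}=\frac1q+\frac{q-1}q\,\tau_J(u,v)\in[0,1]\,,\label{eq:dZ}\\
\partial_{J_e}\pi_J(A)&=\frac{\Cov_{\pi_J}(\one_A,\omega_e)}{p_e}\in[-1,1]\,.\label{eq:dA}
\end{align}
\end{enumerate}

Let $\pi^\free$ be the free random-cluster measure on $\Z^d$ at $\beta_c$, the increasing limit of the measures on boxes, and let $\tau^\free(x,y)=\pi^\free(x\leftrightarrow y)$. It is invariant under the symmetries of $\Z^d$, and it dominates every $\pi_J$ on a finite subgraph of $\Z^d$ with $J\leq\beta_c$. Set
\[
e_y=\{y,y+\fe_1\}\,,\qquad \vartheta_r=\pi^\free\big(0\leftrightarrow\{y:\|y\|_\infty=r\}\big)\,.
\]
Then $\kappa$ and $\lambda$ are the exponential decay rates in $j$ of $\tau^\free(0,j\fe_d)$ and of $\Cov_{\pi^\free}(\omega_{e_0},\omega_{e_{j\fe_d}})$. For integer $q$, these two quantities are constant multiples of those in \eqref{eq:kappa}--\eqref{eq:lambda}.

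The $\Red$ boundary and the field are encoded by a ghost vertex $\fg$. The \emph{red couplings} on $\Lambda_{n,H}\cup\{\fg\}$ equal $\beta$ on the lattice edges of $\Lambda_{n,H}$, and equal
\[
h+\beta\,\big|\{y\in\bH\setminus\Lambda_{n,H}:y\sim x\}\big|
\]
on $\{x,\fg\}$. Under the red couplings on $\Lambda_{N,N}\cup\{\fg\}$, the probability of $\{k\fe_d\leftrightarrow\fg\}$ is $m_k(\beta,h,N)$. For non-integer $q$ we take these identities as definitions, with $\beta_c$ the percolation threshold.

\subsection*{Conventions}
The constants $c,C>0$ depend only on $d$ and $q$, the constants $C_\epsilon$ also on $\epsilon$, and all may change from line to line. Since $m_k$ increases with $\beta$ and is at most $1$, we assume from now on that $\beta\geq\beta_c$ and that $\delta$ is small. Note that $N\geq1/\delta$ is then large. We set $n=\lfloor N/2\rfloor$.

\subsection{Lowering the wall by one layer}
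Let $\cW=\{-n,\ldots,n\}^{d-1}\times\{0\}$ be the layer just below $\Lambda_{n,H}$, and let $\tilde E$ be the set of lattice edges of $\cW\cup\Lambda_{n,H}$ with at least one endpoint in $\cW$.

\begin{definition}[Upper and lower couplings]
For $H\geq1$ and $s\geq0$, define couplings $J_{H,s}\geq J'_{H,s}$ on $\cW\cup\Lambda_{n,H}\cup\{\fg\}$ as follows. Both equal $s$ on $\tilde E$, and neither joins $\cW$ to $\fg$. On $\Lambda_{n,H}\cup\{\fg\}$, the upper couplings $J_{H,s}$ are the red ones, while the lower couplings $J'_{H,s}$ equal $\beta_c$ on lattice edges and $0$ on edges to $\fg$. For an edge $e$, let
\[
\Delta_{H,s}(e)=\pi_{J_{H,s}}(\omega_e=1)-\pi_{J'_{H,s}}(\omega_e=1)\geq0\,.
\]
\end{definition}

\begin{proposition}\label{prop:wall}
Let $d\geq2$ and $q>1$. There exist an integer $H\in[n,2n)$ and $s\in[\beta_c/2,\beta_c]$ such that
\[
\sum_{e\in\tilde E}\Delta_{H,s}(e)\leq C\delta n^{d-1}\,.
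\]
\end{proposition}

\begin{proof}
Let $\Psi(H,s)=\log Z_{J_{H,s}}-\log Z_{J'_{H,s}}$. By \eqref{eq:dZ}, this is nonnegative and at most the sum of the differences between the couplings. Hence, for $H\leq2n$,
\begin{equation}\label{eq:Psi-bound}
0\leq\Psi(H,0)\leq C(\beta-\beta_c+h)n^d+Cn^{d-1}\leq C\delta n^d\,.
\end{equation}

At $s=0$ the vertices of $\cW$ are isolated, and they contribute the same factor to both partition functions. Ignoring such vertices, translation by $\fe_d$ turns $J'_{H,\beta_c}$ into $J'_{H+1,0}$, and turns $J_{H,\beta_c}$ into couplings that are at most $J_{H+1,0}$. Since $Z_J$ increases with $J$,
\[
\Psi(H,\beta_c)-\Psi(H,0)\leq\Psi(H+1,0)-\Psi(H,0)\,.
\]
The right-hand sides telescope when summed over $n\leq H<2n$. By \eqref{eq:Psi-bound} and \eqref{eq:dZ}, some $H$ in this range therefore satisfies
\[
C\delta n^{d-1}\geq\Psi(H,\beta_c)-\Psi(H,0)=\int_0^{\beta_c}\frac1{1-e^{-s}}\sum_{e\in\tilde E}\Delta_{H,s}(e)\,\mathrm ds\,.
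\]
The integrand is nonnegative, so the claim follows by restricting the integral to $[\beta_c/2,\beta_c]$.
\end{proof}

Fix such $H$ and $s$. Write $\pi,\pi'$ for the upper and lower measures, $\tau,\tau'$ for their connection probabilities, and $\Delta=\Delta_{H,s}$. Note that $\pi^\free$ dominates $\pi'$. For $x\in\cW$ we have $\Lambda_{n,H}\subset x+\Lambda_{N,N}$. Wiring the rest of the latter box to $\fg$ and adding the edges of $\tilde E$ can only increase connection probabilities, so
\begin{equation}\label{eq:mk-upper}
\pi(x+k\fe_d\leftrightarrow\fg)\geq m_k(\beta,h,N)\qquad\text{for all $x\in\cW$ and $1\leq k\leq n$}\,.
\end{equation}

\subsection{Comparing two-point functions along the wall}
The next two lemmas are the only places where $q$ must be an integer.

\begin{lemma}\label{lem:wronskian}
Let $q\geq3$ be an integer, and let $J\geq J'\geq0$ be finite couplings on a finite graph $(V,E)$. For all $x,u,v\in V$,
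\[
\big(\tau_J(x,v)\tau_{J'}(x,u)-\tau_J(x,u)\tau_{J'}(x,v)\big)^2\leq\tau_J(x,u)\big(\tau_J(u,v)-\tau_{J'}(u,v)\big)\,.
\]
\end{lemma}

\begin{proof}
Identify the colors with the angles in $\frac{2\pi}q\Z/2\pi\Z$, and let $\theta\sim\mu_J$ and $\theta'\sim\mu_{J'}$ be independent. Write $\theta_{yz}=\theta_y-\theta_z$, and likewise for other angles. For integer charges $(k_y)$, the mean of $\cos(\sum_yk_y\theta_y)$ is the $\pi_J$-probability that every cluster has total charge $0$ modulo $q$, and the mean of the corresponding sine is zero. In particular $\E\cos\theta_{yz}=\tau_J(y,z)$.

Let $\Gamma=(\frac\pi q\Z/2\pi\Z)^V$, and call $(\alpha,\gamma)\in\Gamma^2$ \emph{admissible} if $\alpha_y-\gamma_y\in\frac{2\pi}q\Z$ for all $y$. The map
\[
(\alpha,\gamma)\mapsto(\theta,\theta')=(\alpha-\gamma,\alpha+\gamma)
\]
is a surjective homomorphism from the group of admissible pairs to the group of pairs of colorings, so its fibers have equal size. Since $\one_{\{\theta_y=\theta_z\}}=\frac1q\sum_{j=0}^{q-1}\cos j\theta_{yz}$, we may sample $(\theta,\theta')$ by drawing $(\alpha,\gamma)\in\Gamma^2$ with probability proportional to
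\begin{multline*}
K(\alpha,\gamma)=\prod_{y\in V}\frac{1+\cos q\alpha_y\cos q\gamma_y}2\\
\times\prod_{e=\{y,z\}\in E}\ \prod_{j=0}^{q-1}\exp\Big(\frac{J_e+J'_e}q\cos j\alpha_{yz}\cos j\gamma_{yz}+\frac{J_e-J'_e}q\sin j\alpha_{yz}\sin j\gamma_{yz}\Big)\,.
\end{multline*}
(The first product is the indicator of admissibility.) As $J\geq J'$, expanding the exponentials writes $K$ as a nonnegative combination of kernels $F(\alpha)F(\gamma)$ with $F$ real. So $K$ is symmetric and positive semidefinite, and by Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\E[f(\alpha)g(\gamma)]^2\leq\E[f(\alpha)f(\gamma)]\,\E[g(\alpha)g(\gamma)]\qquad\text{for all $f,g:\Gamma\to\R$}\,.
\end{equation}

Take $f(\alpha)=\sin\alpha_{uv}$ and $g(\alpha)=\sin(2\alpha_x-\alpha_u-\alpha_v)$. Using $2\sin A\sin B=\cos(A-B)-\cos(A+B)$ and $2\gamma_x=\theta'_x-\theta_x$, we get
\begin{align*}
2\E[f(\alpha)g(\gamma)]&=\E\cos(\theta_{xv}+\theta'_{ux})-\E\cos(\theta_{ux}+\theta'_{xv})\\
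&=\tau_J(x,v)\tau_{J'}(x,u)-\tau_J(x,u)\tau_{J'}(x,v)\,,\\
2\E[f(\alpha)f(\gamma)]&=\tau_J(u,v)-\tau_{J'}(u,v)\,,\\
2\E[g(\alpha)g(\gamma)]&=\E\cos(2\theta_x-\theta_u-\theta_v)-\E\cos(2\theta'_x-\theta'_u-\theta'_v)\,.
\end{align*}
In the last line the second mean is nonnegative. The first is at most $\tau_J(x,u)$, because on $\{u\nleftrightarrow x\}$ the cluster of $u$ has charge $-1$ or $-2$, and neither vanishes modulo $q\geq3$. Now apply \eqref{eq:CS}.
\end{proof}

We also need the following consequence of the infrared bound, derived in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:infrared}
Let $d\geq3$ and $q\geq2$ be integers. For every integer $R\geq1$ there is a vertex $z\in\{-R,\ldots,R\}^{d-1}\times\{0\}$ with $\tau^\free(0,z)\leq CR^{2-d}$.
\end{lemma}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
By FKG and finite energy, applied to the vertical path from $\fe_d$ to $k\fe_d$, we have $m_k\leq C^{k-1}m_1$. It thus suffices to treat $k=1$. Let
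\[
M=\min_{u\in\cW}\pi(u\leftrightarrow\fg)>0\,.
\]
Since $s\geq\beta_c/2$, the same argument and \eqref{eq:mk-upper} give $m_1(\beta,h,N)\leq CM$. Moreover, by FKG,
\begin{equation}\label{eq:tau-lower}
\tau(x,u)\geq M^2\qquad\text{for all $x,u\in\cW$}\,.
\end{equation}

Let $R=\lfloor\delta^{-1/(3d-4)}\rfloor\leq N^{1/5}\leq n$. Take $z$ from Lemma~\ref{lem:infrared}, and let $P$ be a shortest lattice path from $0$ to $z$. It has at most $dR$ edges. At least $n^{d-1}$ vertices $x$ have $x+P\subset\cW$, and as $x$ ranges over them, the translates of a given edge of $P$ are distinct edges of $\tilde E$. By Proposition~\ref{prop:wall}, one of these $x$ satisfies
\begin{equation}\label{eq:good-path}
\sum_{e\in x+P}\Delta(e)\leq CR\delta\,.
\end{equation}

For $u\in\cW$ put $\rho(u)=\tau'(x,u)/\tau(x,u)$. An edge $e=\{u,v\}\subset\cW$ has coupling $s$ in both systems, so \eqref{eq:dZ} gives $\tau(u,v)-\tau'(u,v)\leq C\Delta(e)$. Lemma~\ref{lem:wronskian} and \eqref{eq:tau-lower} then yield
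\[
|\rho(u)-\rho(v)|\leq\frac{C\sqrt{\Delta(e)}}{\sqrt{\tau(x,u)}\,\tau(x,v)}\leq CM^{-3}\sqrt{\Delta(e)}\,.
\]
At the ends of the path, $\rho(x)=1$ and $\rho(x+z)\leq M^{-2}\tau^\free(0,z)$. Summing along $x+P$, and using Cauchy--Schwarz with \eqref{eq:good-path}, we obtain
\[
1\leq CM^{-2}R^{2-d}+CM^{-3}R\sqrt\delta\,.
\]
One of the two terms is at least $1/2$, so $M\leq C\max\{R^{(2-d)/2},R^{1/3}\delta^{1/6}\}$. By the choice of $R$, both entries are at most $C\delta^{(d-2)/(6d-8)}$.
\end{proof}

\section{An upper bound in terms of the bulk rates}\label{sec:refined}

In this section we prove Theorem~\ref{thm:rates}; from here on $d\geq2$ and $q>1$ is real. We first bound the growth of $\Delta$ with the height, and then bound its effect on a cluster that starts near the wall. We use the following facts about $\pi^\free$, whose proof in Section~\ref{sec:rates} takes only Lemmas~\ref{lem:transport} and~\ref{lem:pivotal} from this section.

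\begin{proposition}\label{prop:rates}
The limits $\kappa$ and $\lambda$ exist and are finite, and $\vartheta_r\leq C(1+r)^{d-1}e^{-\kappa r}$ for all $r\geq0$. If $\kappa>0$, then $\kappa\leq\lambda\leq2\kappa$.
\end{proposition}

\subsection{Growth of the energy difference away from the wall}
A discrepancy at one edge forces a discrepancy at any other, in an amount governed by the lower measure alone.

\begin{lemma}\label{lem:transport}
Let $J\geq J'$ be couplings on a finite graph, and let $e\neq f$ be edges with $0<J'_f\leq J_f<\infty$. Then
\[
\pi_J(\omega_e=1)-\pi_{J'}(\omega_e=1)\geq\Cov_{\pi_{J'}}(\omega_e,\omega_f)\,\big(\pi_J(\omega_f=1)-\pi_{J'}(\omega_f=1)\big)\,.
\]
\end{lemma}

\begin{proof}
Let $b_i=\pi_{J'}(\omega_e=1\mid\omega_f=i)$ for $i=0,1$. By monotonicity, $\pi_J(\omega_e=1\mid\omega_f=i)\geq b_i$. Hence
\[
\pi_J(\omega_e=1)\geq b_0+(b_1-b_0)\,\pi_J(\omega_f=1)\,,
\]
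with equality when $J$ is replaced by $J'$. Subtract the two, and note that $b_1-b_0$ is the (nonnegative) covariance divided by the variance of $\omega_f$, which is less than $1$.
\end{proof}

For edges $e\neq f$, let $\cT_{e,f}$ be the event that, once $e$ and $f$ are deleted from $\omega$, there are two distinct clusters each of which contains one endpoint of $e$ and one endpoint of $f$.

\begin{lemma}\label{lem:pivotal}
If $J_e,J_f\in[\beta_c/2,\beta_c]$, then $\Cov_{\pi_J}(\omega_e,\omega_f)\geq c\,\pi_J(\cT_{e,f})$. In particular, on a box of $\Z^d$ with all couplings in $[\beta_c/2,\beta_c]$, any two edges of a unit square in the box have covariance at least $c$.
\end{lemma}

\begin{proof}
Let $\eta$ be the configuration off $\{e,f\}$. The conditional means of $\omega_e$ and $\omega_f$ increase with $\eta$, so by FKG the covariance is at least the mean of $\Cov(\omega_e,\omega_f\mid\eta)$. This conditional covariance is always nonnegative. On $\cT_{e,f}$, the four states of $(\omega_e,\omega_f)$ have weights proportional to $q,v_e,v_f,v_ev_f$, where $v_e=e^{J_e}-1$, and so it equals
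\[
\frac{(q-1)v_ev_f}{(q+v_e+v_f+v_ev_f)^2}\geq c\,.
\]
For the second assertion, use finite energy to open the other two edges of the square and to close all the edges, apart from its own four, that touch it.
\end{proof}

For a vertex $y$, write $\bar y=y-y_d\fe_d$ for its projection to height zero.

\begin{lemma}\label{lem:growth}
Let $\epsilon>0$, and let $\delta$ be small enough in terms of $\epsilon$. Every edge $f=\{y,y+\fe_i\}$ with $y_d\geq0$ and $\|y\|_\infty\leq3n/4$ satisfies
\[
\Delta(f)\leq C_\epsilon\,e^{(\lambda+\epsilon)y_d}\,\Delta(e_{\bar y})\,.
\]
\end{lemma}

\begin{proof}
Choose $L$ with $\Cov_{\pi^\free}(\omega_{e_0},\omega_{e_{L\fe_d}})>e^{-(\lambda+\epsilon)L}$. The two edge variables and their product are increasing local functions. So there is $L_0>L$ such that the same inequality holds for every measure that lies stochastically between $\pi^\free$ and the free measure at $\beta_c$ on $[-L_0,L_0]^d$. We may assume $n\geq4L_0$. If $\|w\|_\infty\leq3n/4$ and $w_d>L_0$, then $w+[-L_0,L_0]^d\subset\Lambda_{n,H}$, and the translate of $\pi'$ by $-w$ is such a measure. Lemma~\ref{lem:transport} gives
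\[
\Delta(e_{w+L\fe_d})\leq e^{(\lambda+\epsilon)L}\Delta(e_w)\,.
\]
Also, by Lemmas~\ref{lem:transport} and~\ref{lem:pivotal}, the values of $\Delta$ on two edges of a unit square of $\cW\cup\Lambda_{n,H}$ are within a factor $C$ of each other.

Now pass from $f$ to $e_y$ across at most one square. Descend in steps of length $L$ for as long as the height reached exceeds $L_0$. Finally, descend to $e_{\bar y}$ across at most $L+L_0$ squares.
\end{proof}

\subsection{Clusters that start near the wall}
Fix $\epsilon>0$ and integers $1\leq k\leq R$ with $R+1\leq n/4$. Averaging Proposition~\ref{prop:wall} gives $x\in\cW$ with $\|x\|_\infty\leq n/2$ and
\[
\sum_{y\in\cW:\,\|y-x\|_\infty\leq R+1}\Delta(e_y)\leq CR^{d-1}\delta\,.
\]
For $k\leq j\leq R$, let
\[
V_j=x+\big(\{-R-1,\ldots,R+1\}^{d-1}\times\{0,\ldots,j+1\}\big)\,,
\]
and let $\partial V_j$ be the union of the faces of $V_j$ other than the bottom one. By Lemma~\ref{lem:growth},
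\begin{equation}\label{eq:Delta-Vj}
\sum_{f\subset V_j}\Delta(f)\leq C_\epsilon R^d\,e^{(\lambda+\epsilon)j}\,\delta\,.
\end{equation}

Let $\hat\pi$ be the measure that has the lower couplings on the edges inside $V_R$ and on those from $V_R$ to $\fg$, and the upper couplings elsewhere. It lies stochastically between $\pi'$ and $\pi$. No vertex of $V_R$ is adjacent to $\bH\setminus\Lambda_{n,H}$, so the couplings of $\hat\pi$ and $\pi$ differ by at most $CR^d\delta$ in total. With $w=x+k\fe_d$, we deduce from \eqref{eq:dA} and \eqref{eq:mk-upper} that
\begin{equation}\label{eq:hat-pi}
m_k(\beta,h,N)\leq\hat\pi(w\leftrightarrow\fg)+CR^d\delta\,.
\end{equation}

Let $A_j$ be the event that the cluster of $w$ is contained in $V_j\setminus\partial V_j$ and has maximal height exactly $j$. The events $A_k,\ldots,A_R$ and $\{w\leftrightarrow\fg\}$ are pairwise disjoint. The point of the next claim is that the discrepancy \eqref{eq:Delta-Vj} is multiplied by the cost of reaching height $j$.

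\begin{claim}\label{clm:product}
For $k\leq j\leq R$, we have $\pi'(A_j)-\hat\pi(A_j)\leq\vartheta_{j-k}\sum_{f\subset V_j}\Delta(f)$.
\end{claim}

\begin{proof}
Let $\cS\supset\partial V_j$ be the set of vertices joined to $\partial V_j$ by open edges inside $V_j$. Under both $\pi'$ and $\hat\pi$, every edge of positive coupling that touches $V_j\setminus\partial V_j$ lies inside $V_j$. Hence, given $\cS$, the configuration on $V_j\setminus\cS$ has the same law under the two measures, namely the free random-cluster measure on that set with the lower couplings. So
\[
\psi:=\pi'(A_j\mid\cS)=\hat\pi(A_j\mid\cS)
\]
is one function of the edges inside $V_j$. It vanishes if $w\in\cS$. Otherwise it is at most $\vartheta_{j-k}$, because this free measure is dominated by $\pi^\free$.

Under a monotone coupling of $\pi'$ and $\hat\pi$, an edge $f$ has different states with probability at most $\Delta(f)$. The two values of $\psi$ thus differ with probability at most $\sum_{f\subset V_j}\Delta(f)$, and when they differ, they do so by at most $\vartheta_{j-k}$.
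\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:rates}}}]
The inequalities $\kappa\leq\lambda\leq2\kappa$ are part of Proposition~\ref{prop:rates}. Take $R=\lceil\lambda^{-1}\log(1/\delta)\rceil$. Since $N\geq1/\delta$, we have $R+1\leq n/4$ for small $\delta$. We may assume $k\leq R$, as otherwise $e^{\kappa k}\delta^{\kappa/\lambda}\geq1$.

Under $\pi'$, if none of $A_k,\ldots,A_R$ occurs then $w\leftrightarrow\partial V_R$, which has probability at most $\vartheta_{R+1-k}$. Therefore
\[
\hat\pi(w\leftrightarrow\fg)\leq1-\sum_{j=k}^R\hat\pi(A_j)\leq\vartheta_{R+1-k}+\sum_{j=k}^R\big(\pi'(A_j)-\hat\pi(A_j)\big)\,.
\]
Combining this with \eqref{eq:hat-pi}, Claim~\ref{clm:product}, \eqref{eq:Delta-Vj} and the bound on $\vartheta_r$ in Proposition~\ref{prop:rates},
\begin{align*}
m_k(\beta,h,N)&\leq CR^d\delta+CR^{d-1}e^{-\kappa(R-k)}+C_\epsilon R^{2d-1}e^{\kappa k}\delta\sum_{j=k}^Re^{(\lambda-\kappa+\epsilon)j}\\
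&\leq C_\epsilon R^{2d}\,e^{\kappa k}\,\delta^{(\kappa-\epsilon)/\lambda}\,.
\end{align*}
The last step used $\lambda\geq\kappa$ and $1\leq\delta e^{\lambda R}\leq e^\lambda$. Since $R=O(\log(1/\delta))$ and $\epsilon>0$ is arbitrary, the theorem follows.
\end{proof}

\begin{remark}
The bounds \eqref{eq:Delta-Vj} and \eqref{eq:hat-pi} do not require $\kappa>0$. Keep $R$ fixed, take $k=1$, and bound $\hat\pi(w\leftrightarrow\fg)$ by $\hat\pi(w\leftrightarrow\partial V_R)\leq\vartheta_R+\sum_{f\subset V_R}\Delta(f)$. Sending $\delta\to0$ and then $R\to\infty$ shows that $m_1(\beta_c)\leq\pi^\free(0\leftrightarrow\infty)$ for every $d\geq2$ and every real $q>1$.
\end{remark}

\section{Comparison of the spin and energy rates}\label{sec:rates}

We now prove Proposition~\ref{prop:rates}. Write $\mathsf C(e,f)=\Cov_{\pi^\free}(\omega_e,\omega_f)$.

\subsection{Existence of the rates}
By FKG, the positive sequence $\tau^\free(0,j\fe_d)$ is supermultiplicative. By Fekete's lemma, $\kappa$ exists, is finite, and satisfies $\tau^\free(0,j\fe_d)\leq e^{-\kappa j}$. If $y_d\geq0$, then reflection in the horizontal plane through $y$ and FKG give $\tau^\free(0,y)^2\leq\tau^\free(0,2y_d\fe_d)$. By symmetry,
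\begin{equation}\label{eq:tau-decay}
\tau^\free(0,y)\leq e^{-\kappa\|y\|_\infty}\qquad\text{for all $y\in\Z^d$}\,,
\end{equation}
and a union bound gives the stated bound on $\vartheta_r$.

Next, let $e,f,g$ be distinct edges. Apply Lemma~\ref{lem:transport} in a large box, with $J'\equiv\beta_c$ and with $J$ obtained from it by setting $J_g=\infty$. Multiplying by $\pi_{J'}(\omega_g=1)$ and letting the box grow, we get
\[
\mathsf C(e,g)\geq\mathsf C(e,f)\,\mathsf C(f,g)\,,
\]
an analog of Graham's inequality for the Ising model~\cite{Gra}. So $\mathsf C(e_0,e_{j\fe_d})$ is supermultiplicative, and it is positive by Lemma~\ref{lem:pivotal}. Hence $\lambda$ exists and is finite, and the same reflection argument gives
\begin{equation}\label{eq:C-decay}
\mathsf C(e_y,e_{y'})\leq e^{-\lambda|y_d-y'_d|}\qquad\text{for all $y,y'\in\Z^d$}\,.
\end{equation}

\subsection{The two inequalities}

\begin{lemma}\label{lem:lambda-lower}
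We have $\lambda\geq\kappa$.
\end{lemma}

\begin{proof}
Work in a large box with free boundary conditions. Let $U$ be the union of the clusters of the endpoints of $e_0$, and reveal all edges that touch $U$. If $f=e_{j\fe_d}$ is not among them, then by monotonicity its conditional probability of being open is at most the unconditional one. So the covariance of $\omega_{e_0}$ and $\omega_f$ is at most the probability that $f$ touches $U$. By \eqref{eq:tau-decay}, this is at most $4e^{-\kappa j}$.
\end{proof}

For the other direction we build two long parallel clusters, concatenating finite ones in the manner of Kunz and Souillard~\cite{KuS}.

\begin{lemma}\label{lem:lambda-upper}
If $\kappa>0$, then $\lambda\leq2\kappa$.
\end{lemma}

\begin{proof}
For a finite subgraph $F$ of $\Z^d$, let $Q(F)$ be the $\pi^\free$-probability that the open edges touching $V(F)$ are exactly those of $F$. Comparing weights in a finite box and passing to the limit,
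\[
Q(F)=(e^{\beta_c}-1)^{|E(F)|}\,q^{\mathsf k(F)-|V(F)|}\;\pi^\free\big(\text{all edges touching $V(F)$ are closed}\big)\,.
\]
Three properties follow. First, by FKG, $Q(F_1\cup F_2)\geq Q(F_1)Q(F_2)$ if $F_1$ and $F_2$ are vertex-disjoint. Second, adding an edge between two vertices of $F$ multiplies $Q$ by at least $c$. Third, a single vertex has $Q\geq c$.

Let $r$ be large. Since $\kappa>0$, the cluster of $0$ contains $r\fe_d$ and lies in $[-3r,3r]^d$ with probability at least $\tau^\free(0,r\fe_d)-\vartheta_{3r}\geq e^{-(\kappa+o(1))r}$. There are at most $(6r+1)^{2d}$ choices for a lowest and a highest vertex of this cluster. Fix the most likely pair, and translate the lowest vertex to the origin. We obtain a vertex $y$ with $y_d\geq r$ such that
\begin{equation}\label{eq:animals}
Q_r:=\sum_{F\in\cA}Q(F)\geq e^{-(\kappa+o(1))r}\,,
\end{equation}
where $\cA$ is the family of connected subgraphs of $[-6r,6r]^{d-1}\times[0,y_d]$ that contain $0$ and $y$.

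Let $z=y+\fe_d$, $b=12r+1$ and $j\geq1$. Given $F_i,F'_i\in\cA$ for $0\leq i<j$, take the union of the following vertex-disjoint graphs:
\begin{itemize}
\item $F_i+iz$ and $F'_i+iz+b\fe_1$, for $0\leq i<j$;
\item the single vertices $-\fe_d+t\fe_1$ (the bottom row) and $jz+t\fe_1$ (the top row), for $0\leq t\leq b$.
\end{itemize}
Add the edges $\{iz-\fe_d,iz\}$ for $0\leq i\leq j$, and their translates by $b\fe_1$. Add also all edges of the two rows except the leftmost ones, $e=e_{-\fe_d}$ and $f=e_{jz}$. The resulting graph $F$ satisfies
\[
Q(F)\geq c^{\,j+r}\prod_{i<j}Q(F_i)Q(F'_i)\,.
\]

The graph $F$ has two components, and both $e$ and $f$ join one to the other. So the local event defining $Q(F)$ implies $\cT_{e,f}$. On this event, $F$ is the union of the clusters of the endpoints of $e$, and $F$ determines the $F_i$ and $F'_i$. Different choices therefore give disjoint events. We apply Lemma~\ref{lem:pivotal} in a large box, pass to the limit, and use \eqref{eq:C-decay} to get
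\[
e^{-\lambda jr}\geq\mathsf C(e,f)\geq c^{\,j+r}\,Q_r^{2j}\,.
\]
Taking $j$-th roots and letting $j\to\infty$ gives $e^{-\lambda r}\geq c\,Q_r^2$. Letting $r\to\infty$ and using \eqref{eq:animals} gives $\lambda\leq2\kappa$.
\end{proof}

Lemmas~\ref{lem:lambda-lower} and~\ref{lem:lambda-upper} complete the proof of Proposition~\ref{prop:rates}.

\appendix

\section{Proof of Lemma~\ref{lem:infrared}}\label{sec:appendix}

Represent the colors by the unit vectors pointing to the vertices of a regular simplex in $\R^{q-1}$, so that the spins satisfy $S_x\cdot S_y=(q\one_{\{\sigma_x=\sigma_y\}}-1)/(q-1)$. The infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS} (see~\cite[\S3]{Bis} for this setting) states that on a torus of even side length, every real function $v$ with zero sum satisfies
\[
\sum_{x,y}v_xv_y\langle S_x\cdot S_y\rangle_\beta\leq\frac C\beta\sum_{x,y}v_xv_y\,G(x,y)\,,
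\]
where $G$ is the inverse of the (positive) graph Laplacian on functions with zero sum.

Let $\beta_c/2\leq\beta<\beta_c$. The Gibbs measure on $\Z^d$ is then unique, and its two-point function is the connection probability $\tau_\beta(x,y)$ of the free random-cluster measure. This tends to zero as $|x-y|\to\infty$, because all clusters are finite. Letting the torus grow, the inequality holds for $\tau_\beta$ and finitely supported $v$ with zero sum, with $G$ now the Green function of $\Z^d$, which obeys $G(x,y)\leq C(1+|x-y|)^{2-d}$.

Let $B=\{1,\ldots,R\}^{d-1}\times\{0\}$, take $v=\one_B-\one_{B+t\fe_d}$, and send $t\to\infty$. The cross terms vanish, leaving
\[
\sum_{x,y\in B}\tau_\beta(x,y)\leq C\sum_{x,y\in B}(1+|x-y|)^{2-d}\leq CR^d\,.
\]
Free connection probabilities are increasing limits of finite-volume ones, which are continuous and increasing in $\beta$. Hence $\tau_\beta\uparrow\tau^\free$ as $\beta\uparrow\beta_c$, and the last bound holds for $\tau^\free$. The sum has $R^{2d-2}$ terms, so one of them is at most $CR^{2-d}$; take $z=y-x$ for that term. \qed

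\end{document}
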